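\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\htt}{\operatorname{ht}}

\title[Nilmanifolds and sums of three squares]{Polynomial orbits on nilmanifolds along sums of three squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative equidistribution theorem for polynomial orbits on nilmanifolds of arbitrary step, where the parameter runs through the integer solutions of $x^2+y^2+z^2=n$. As in the theorem of Green and Tao for boxes, all obstructions come from the horizontal torus.
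\end{abstract}

\maketitle

\section{Introduction}

Throughout, $n\not\equiv 7 \bmod 8$ is a large squarefree integer and
\[
S_n=\{v\in\Z^3\colon |v|^2=n\}.
\]
This set has $n^{1/2+o(1)}$ elements. We write $\mu$ for its uniform probability measure and $\E$ for averages. Let $G$ be a connected, simply connected nilpotent Lie group with a lattice $\Gamma$. A map $g\colon\R^3\to G$ is \emph{polynomial of degree at most $d$} if $\log g$ is. We say that $g$ is \emph{$\delta$-equidistributed on $S_n$} if
\[
\Big|\E_{v\in S_n}F(g(v)\Gamma)-\int_{G/\Gamma}F\Big|\leq \delta\Vert F\Vert
\]
for all Lipschitz functions $F$. Here $\Vert F\Vert$ is the sup-norm plus the Lipschitz constant for a fixed Riemannian metric. For a real number or vector, $\Vert\cdot\Vert$ is the distance to the nearest integer point. Our problem is to decide which $g$ are equidistributed.

If $S_n$ is replaced by a box, the answer is due to Leibman \cite{Lei} and, in quantitative form, to Green and Tao \cite{GT}. A \emph{horizontal character} is a continuous homomorphism $\eta\colon G\to\R$ with $\eta(\Gamma)\subseteq\Z$. These form a lattice, on which we fix a norm $|\eta|$. Equidistribution on a box can only fail if $\eta\circ g$ is almost constant modulo $1$ for some small $\eta\neq0$.

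On spheres in $\Z^m$ the circle method treats linear orbits on tori when $m\geq5$, see \cite{MSW,Ma1}. With the Kloosterman refinement Magyar \cite{Ma2} obtained an approximation to the relevant exponential sums with relative error
\[
O(n^{-\frac{m-3}{4}+\varepsilon}).
\]
This says nothing for $m=3$. In that dimension the work of Iwaniec \cite{Iw}, Duke \cite{Du} and Duke and Schulze-Pillot \cite{DSP} gives the distribution of $v/\sqrt n$ and of $v$ in residue classes. This covers those $g$ which are products of a slowly varying and a periodic map. Related problems for torus orbits in products and semidirect products have been studied by measure rigidity under splitting conditions, see \cite{EL,Kh}.

In this paper we treat arbitrary nilmanifolds and arbitrary real coefficients in dimension three. For a real polynomial $P$ of degree at most $d$, let $\htt_n(P)$ be the least $H\geq1$ such that
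\[
P(x)=\frac{P_0(x)}{b}+P_1\Big(\frac{x}{\sqrt n}\Big)\quad\text{for all }x\in\R^3\text{ with }|x|^2=n.
\]
Here $b\leq H$ is a positive integer, $P_0$ has integer coefficients, $P_1$ has real coefficients bounded by $H$, and both have degree at most $d$. We prove the following.

\begin{theorem}\label{th:main}
Fix $G/\Gamma$, $d\geq1$ and $0<\theta<1$. There is a constant $C$ with the following property. Let $n\geq C$ be squarefree with $n\not\equiv7\bmod 8$, let
\[
\exp(-(\log n)^{\theta})\leq\delta\leq\tfrac12,
\]
and let $g\colon\R^3\to G$ be polynomial of degree at most $d$. If $g$ is not $\delta$-equidistributed on $S_n$, then there is a horizontal character $\eta\neq0$ with
\[
|\eta|+\htt_n(\eta\circ g)\leq\delta^{-(\log\log n)^C}.
\]
\end{theorem}

The height is easily read off from spherical harmonics. Let $\mathcal H_j$ be the lattice of harmonic forms of degree $j$ with integer coefficients, and fix a basis $(H_{j,i})_i$. On the sphere $|x|^2=n$ we can write $P=\sum\alpha_{j,i}H_{j,i}$ in a unique way. Put
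\[
h_j(\alpha)=\min_{b\geq1}\big(b+n^{j/2}\Vert b\alpha\Vert\big)\quad\text{and}\quad h(P)=\max_{j\geq1,\,i}h_j(\alpha_{j,i}).
\]
The decomposition $\Q[x]=\bigoplus|x|^{2m}\mathcal H_j\otimes\Q$ has bounded denominators in bounded degree. Hence
\begin{equation}
h(P)\ll\htt_n(P)^2\quad\text{and}\quad\htt_n(P)\ll h(P)^{O(1)}.\label{eq:height}
\end{equation}
We record two consequences of the theorem.

\begin{cor}\label{cor:dio}
Let $g$ be a fixed polynomial map and $B>0$. Suppose that for all horizontal characters $\eta\neq0$ we have $\eta(g(v))=\eta(g(0))+\xi_\eta\cdot v$ with $\Vert\xi_\eta\Vert\gg|\eta|^{-B}$. Then, for every $\theta<1$ and all large $n$, the map $g$ is $\exp(-(\log n)^\theta)$-equidistributed on $S_n$. In particular, each of
\[
\sqrt2\,x\lfloor\sqrt3\,y\rfloor\quad\text{and}\quad\sqrt2\,x\lfloor\sqrt3\,x\rfloor,\qquad (x,y,z)\in S_n,
\]
becomes equidistributed modulo $1$ as $n\to\infty$.
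\end{cor}
\begin{proof}
Otherwise Theorem~\ref{th:main} and \eqref{eq:height} give $\eta\neq0$ and $b\geq1$ of size $n^{o(1)}$ with $\Vert\xi_{b\eta}\Vert\leq n^{-1/2+o(1)}$, against the hypothesis. For the examples we use the Heisenberg nilmanifold, on which the point $(a,b,c)$ reduces to $(\{a\},\{b\},\{c-a\lfloor b\rfloor\})$. Take $g=(\sqrt2x,\sqrt3y,0)$ and $g=(\sqrt2x,\sqrt3x,0)$. The hypothesis holds by Liouville's inequality.
\end{proof}

The second consequence is a minor arc estimate for the correlation of $r_2(n-z^2)$ with nilsequences, where $r_2$ counts representations as a sum of two squares.

\begin{cor}\label{cor:r2}
Let $n$ be large, let $\delta$ and $C$ be as in Theorem~\ref{th:main}, and put $\kappa=\delta^{(\log\log n)^{C+1}}$. Let $g\colon\R\to G$ be polynomial of degree at most $d$. Suppose that $g$ is $\kappa$-equidistributed on every arithmetic progression in $[-\sqrt n,\sqrt n]\cap\Z$ with at least $\kappa\sqrt n$ terms. Then
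\[
\Big|\frac{1}{|S_n|}\sum_{|z|<\sqrt n}r_2(n-z^2)F(g(z)\Gamma)-\int_{G/\Gamma}F\Big|\leq\delta\Vert F\Vert .
\]
\end{cor}
\begin{proof}
Otherwise there is $\eta\ne0$ such that $|\eta|$ and the height of $\eta(g(z))=\sum a_jz^j$ are at most $H=\delta^{-(\log\log n)^C}$. The monomial $z^j$ has a non-zero component in $\mathcal H_j\otimes\Q$. So \eqref{eq:height} and downward induction on $j$ give $h_j(a_j)\ll H^{O(1)}$ for $j\geq1$. Thus $e(\eta(g(z)))$ is almost constant on a progression with $\gg\sqrt nH^{-O(1)}$ terms, which is a contradiction.
\end{proof}

\begin{rem}
The dimension cannot be lowered, since a circle $x^2+y^2=p$ carries at most eight lattice points. On the other hand, the theorem for boxes in \cite{GT} has the bound $\delta^{-C}$ and allows $\delta$ to be a small negative power of the side length. We do not reach this strength. The loss of $(\log\log n)^C$ in the exponent is why Corollary~\ref{cor:dio} has a Diophantine hypothesis even in its qualitative form.
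\end{rem}

\begin{rem}
We use the recent theorem \cite[Theorem~1.1]{OAI} that no Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$; see also \cite{Liu}. It enters only through Lemma~\ref{lm:primes}. Small split primes also drive the work \cite{BBR} on joint equidistribution, and a zero-free half-plane is used to supply such primes in \cite{Mix}.
\end{rem}

\subsection{Reduction to free nilpotent groups}

We argue along a sequence of pairs $(n,\delta)$ as in Theorem~\ref{th:main} with $n\to\infty$, and we pass to subsequences freely. Groups and degrees are fixed, and implied constants may depend on them. Everything else may vary. A quantity is \emph{tame} if it is bounded by $\delta^{-(\log\log n)^{O(1)}}$. It is \emph{negligible} if its product with every tame quantity tends to $0$. Note that $\log n$ is tame, that $M^{(\log\log n)^{O(1)}}$ is tame if $M$ is, and that tame quantities are $n^{o(1)}$.

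A real number $\alpha$ is \emph{$j$-major} if $h_j(\alpha)$ is tame. Consider finitely many real numbers $\beta_m$, each with an assigned degree $j_m\geq1$. We call $\beta=(\beta_m)$ \emph{independent} if there is no $j$ and no subsequence along which a non-trivial combination $\sum_{j_m=j}c_m\beta_m$, with tame integers $c_m$, is $j$-major.

Let $V_j=\Hom(\mathcal H_j,\Z)$, and let $\nu_j(v)\in V_j\otimes\R$ be evaluation at $v$. Let $N$ be the free nilpotent Lie group of step $s$ on $\bigoplus_mV_{j_m}\otimes\R$. We identify it with its Lie algebra. It has a natural lattice $\Lambda$, described in Section~\ref{sec:nil}. Define
\[
X(v)=X_\beta(v)=(\beta_m\nu_{j_m}(v))_m\in N.
\]
The advantage of this model is that rotations act on $N$ by automorphisms and $X(\gamma v)=\gamma X(v)$. In Section~\ref{sec:nil} we deduce Theorem~\ref{th:main} from the following statement.

\begin{theorem}\label{th:free}
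Let $\beta$ be independent. Let $F$ be a function on $S^2\times(\Z/b\Z)^3\times N/\Lambda$, where $b$ and $\Vert F\Vert$ are tame. Suppose that the integral of $F$ over the last variable vanishes identically. Then
\[
\E_{v\in S_n}F\Big(\frac v{\sqrt n},v,X(v)\Lambda\Big)
\]
is negligible.
\end{theorem}

\subsection{The method}

The proofs for boxes rest on van der Corput's inequality, and there are no translations that preserve $S_n$. We use instead the commuting permutations $T_p$ of $S_n$ attached to split primes $p$. They go back to Venkov and Linnik, see \cite{EMV}. If $f(v)$ is the summand in Theorem~\ref{th:free}, then we can insert two extra averages at no cost:
\[
\E_vf(v)=\E_v\,\E_{\ell\asymp L}\,\E_{a\mid q}f(T_aT_\ell v).
\]
Here $\ell$ runs over split primes and $q$ is a product of many small split primes. After we freeze all information at the primes dividing $q$ and at infinity, the inner average depends only on $v$ and the integer part of $X(v)$ modulo a power of $\ell$. We show that it is large for very few residue classes. Playing one set of primes against another in this way is an idea of Host \cite{Ho}, see also \cite{BLMV}.

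It remains to rule out that many points of $S_n$ fall into so few classes for many $\ell$. For $s=1$ we construct an auxiliary polynomial, as in the work of Helfgott and Venkatesh \cite{HV} and Walsh \cite{Wal} on ill-distributed sets. This puts our points on an algebraic curve, and the $T_p$ give the curve enough symmetries to identify it. For $s\geq2$ we remove the central coordinate by taking a high moment, and we bound this moment with the Green--Tao theory on a power of $N/\Lambda$. What is left is a rare event in step $s-1$, which the induction hypothesis controls. The use of many primes $\ell$ to pay for the frozen information is reminiscent of the entropy decrement argument \cite{Tao}.

Section~\ref{sec:rot} constructs the maps $T_p$ and contains the automorphic input. Section~\ref{sec:nil} collects what we need about nilmanifolds. Theorem~\ref{th:free} is proved in Section~\ref{sec:main}.

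\section{Rational rotations}\label{sec:rot}

We call a prime $p$ \emph{split} if $p\equiv1\bmod4$ and $\left(\frac{-n}{p}\right)=1$. For each such prime we fix $\iota_p\in\F_p$ with $\iota_p^2=-n$.

\begin{lemma}\label{lm:primes}
For $x\geq(\log n)^{20}$ there are at least $x/(10\log x)$ split primes in $(x,2x]$. Moreover $|S_n|\gg\sqrt n/\log n$.
\end{lemma}
\begin{proof}
Let $\chi$ be one of $\left(\frac{-4}{\cdot}\right)$, $\left(\frac{\pm4n}{\cdot}\right)$. By \cite[Theorem~1.1]{OAI} and the explicit formula,
\[
\sum_{p\leq x}\chi(p)\log p\ll x^{7/8}\log^2(nx)=o(x).
\]
This gives the first claim. As there is no exceptional zero, $L(1,\chi)\gg1/\log n$. The second claim now follows from Gauss's formula for $|S_n|$.
\end{proof}

Let $m$ be a squarefree product of split primes. Let $\mathcal R(m)\subseteq\SO_3(\Q)$ be the set of rotations $v\mapsto xvx^{-1}$, where $x\equiv1\bmod 2$ is a quaternion of norm $m$ with integer coordinates. This set is closed under inversion, and $m\gamma$ is an integer matrix for $\gamma\in\mathcal R(m)$. Let $\mathcal K_p$ be the set of the $p+1$ isotropic lines in $\F_p^3$. The next two lemmas are classical, but we need them in a specific form.

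\begin{lemma}\label{lm:rot}
\begin{enumerate}
\item For $\gamma\in\mathcal R(m)$ and $p\mid m$ we have $m\gamma\equiv uw^t\bmod p$ with non-zero isotropic vectors $u,w$. Put $\lambda_p(\gamma)=\F_pw$. Then $\gamma\mapsto(\lambda_p(\gamma))_{p\mid m}$ is a bijection $\mathcal R(m)\to\prod_{p\mid m}\mathcal K_p$.
\item If $m=ab$, multiplication $\mathcal R(a)\times\mathcal R(b)\to\mathcal R(m)$ is bijective. We have $\lambda_p(\gamma'\gamma)=\lambda_p(\gamma)$ for $p\mid b$, and $\lambda_p(\gamma'\gamma)=\gamma^{-1}\lambda_p(\gamma')$ for $p\mid a$.
\item If $m>1$, all elements of $\mathcal R(m)$ have infinite order.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify the quaternions modulo $p$ with $M_2(\F_p)$. Then $x$ has rank one and the image of $\bar x$ is $\ker x$. A traceless $v$ satisfies $xv\bar x=0$ exactly when it preserves $\ker x$. These $v$ form the plane orthogonal to an isotropic line, and this line determines $\ker x$. This gives the shape of $m\gamma$, where $u$ is isotropic because $\gamma^t\in\mathcal R(m)$.

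If $x$ and $x'$ give the same lines, then $x'\bar x/m$ is an integral quaternion of norm $1$ and is $\equiv1\bmod2$. Hence $x'=\pm x$. By Jacobi's four square theorem $|\mathcal R(m)|=\prod_{p\mid m}(p+1)$, which proves (1). The formulae in (2) are immediate from the definition, and they imply bijectivity. Finally, the trace of $\gamma$ is $4x_0^2/m-1$, where the real part $x_0$ is odd and $x_0^2\leq m$. For $m>1$ this is not an integer.
\end{proof}

For $v\in S_n$ let $\lambda_p(v)$ be the $\iota_p$-eigenline of $w\mapsto v\times w$ on $\F_p^3$. It is isotropic and orthogonal to $v$. Let $\gamma_m(v)\in\mathcal R(m)$ be the element whose lines are $(\lambda_p(v))_{p\mid m}$, and put
\[
T_mv=\gamma_m(v)v.
\]

\begin{lemma}\label{lm:T}
The map $T_m$ is a permutation of $S_n$. For $m=ab$ we have $\gamma_m(v)=\gamma_a(T_bv)\gamma_b(v)$, so that $T_m=T_aT_b$.
\end{lemma}
\begin{proof}
The vector $T_mv$ is integral because $\lambda_p(v)\perp v$. For $p\mid a$ we have $\lambda_p(T_bv)=\gamma_b(v)\lambda_p(v)$, so the product formula follows from Lemma~\ref{lm:rot}. It remains to show that $T_p$ is injective. Write $\gamma=\gamma_p(v)$, $v'=\gamma v$ and $p\gamma\equiv uw^t$. Reducing the identity $v'\times p\gamma x=p\gamma(v\times x)$ modulo $p$ gives $v'\times u=-\iota_pu$. Hence $v'$ determines $\F_pu=\lambda_p(\gamma^{-1})$, and with it $\gamma$ and $v$.
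\end{proof}

The distribution of the lines $\lambda_p(v)$ is governed by Iwaniec's bound for Fourier coefficients of half-integral weight.

\begin{lemma}\label{lm:cells}
Let $R$ be a tame squarefree product of split primes and let $\lambda_p\in\mathcal K_p$ for $p\mid R$. Then
\[
\mu\{v\colon\lambda_p(v)=\lambda_p\text{ for all }p\mid R\}\leq2\prod_{p\mid R}(p+1)^{-1}.
\]
\end{lemma}
\begin{proof}
Let $x,x'$ be solutions of $|x|^2\equiv n\bmod R$. They are equivalent under $\SO_3(\widehat\Z)$. The series $\vartheta_x(z)=\sum_{v\equiv x\bmod R}e(|v|^2z)$ is modular of weight $3/2$ for $\Gamma_1(4R^2)$, see \cite[Proposition~2.1]{Sh}. Its constant term at a cusp $a/c$ is determined by the mean of $e(a|v|^2/c)$ over $x+R\widehat\Z^3$. Thus $\phi=\vartheta_x-\vartheta_{x'}$ is a cusp form.

The $\vartheta_x(z/R)$ are components of the theta series of the lattice $R\Z^3$ with the form $|v|^2/R$, which transforms by a unitary representation. So every $\SL_2(\Z)$-translate of $\phi(z/R)$ is bounded by
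\[
2\sum_{0\neq v\in\frac12\Z^3}e^{-2\pi|v|^2\operatorname{Im}(z)/R}.
\]
It follows that $\phi$ has Petersson norm $\ll R^{O(1)}$.

By \cite[Theorem~1]{Wai}, a uniform version of \cite{Iw,Du}, an $L^2$-normalized cusp form of weight $3/2$, level $M$ and any character, which is orthogonal to the unary theta series, has $n$-th coefficient $\ll M^{O(1)}n^{13/28+\varepsilon}$. Unary theta series do not contribute at squarefree $n>M$. We decompose $\phi$ according to characters and find that the numbers of $v\in S_n$ in the classes $x$ and $x'$ differ by $O(n^{13/28+\varepsilon})$. Hence $\mu$ gives each class the uniform mass up to a factor $1+o(1)$. The map $v\mapsto\lambda_p(v)$ is $\SO_3(\F_p)$-equivariant, and this group is transitive on $\mathcal K_p$. The claim follows.
\end{proof}

Fix an integer $D\geq1$ and let $\ell$ be a large split prime. A \emph{phase} is a function
\[
\psi\colon\SO_3(\Z/\ell^D\Z)\to\ell^{-D}\Z/\Z
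\]
given by a polynomial of degree at most $D$ in the matrix entries, with coefficients in $\ell^{-D}\Z$. There are $\ell^{O(1)}$ phases. They can be evaluated at rational rotations with denominator prime to $\ell$.

\begin{lemma}\label{lm:good}
There are $0<c_0<1$ and $A_0\geq 2$, depending only on $D$, with the following property. Let $q$ be a tame product of $k\geq A_0\log\ell$ distinct split primes, all larger than $16$ and different from $\ell$. Call $v\in S_n$ \emph{$\ell$-good} if
\begin{equation}
\big|\E_{a\mid q}\,e(\psi(\gamma_a(v)))\big|\leq\ell^{-c_0}\label{eq:good}
\end{equation}
for all non-constant phases $\psi$. Then the points which are not $\ell$-good have measure at most $1/\ell$.
\end{lemma}
\begin{proof}
Over $\Z_\ell$ we have $\SO_3\cong\PGL_2$. Let $\Omega\subseteq\SO_3(\Z/\ell^D\Z)$ be the image of $\SL_2$, a subgroup of index two. Write $e(\psi)=\phi_0+\phi_1$, where $\phi_0$ is constant and $\phi_1$ has mean zero on each coset of $\Omega$.

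We first bound $\phi_0$. Let $u(t)\in\Omega$ be the image of
\[
\begin{pmatrix}1&t_1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\t_2&1\end{pmatrix}\begin{pmatrix}1&t_3\\0&1\end{pmatrix}.
\]
For each $\gamma$ the morphism $t\mapsto\gamma u(t)$ is dominant modulo $\ell$. So pull-back of regular functions is injective modulo $\ell$, and hence modulo $\ell^D$. Thus $\psi(\gamma u(t))$ is a polynomial in $t$ of bounded degree, and some coefficient other than the constant term is not integral. Weyl's inequality gives $\E_te(\psi(\gamma u(t)))\ll\ell^{-2c_0}$ for a suitable $c_0$. Averaging over $\gamma$ in a coset, we get $\phi_0\ll\ell^{-2c_0}$.

Next put $\mathsf H_m\phi(\gamma)=\E_{\gamma'\in\mathcal R(m)}\phi(\gamma'\gamma)$, so that $\mathsf H_m=\prod_{p\mid m}\mathsf H_p$. On functions with mean zero on both cosets, $\mathsf H_p$ has $L^2$-norm at most $2\sqrt p/(p+1)\leq1/2$. This is the Ramanujan property of the graphs of Lubotzky, Phillips and Sarnak together with strong approximation, see \cite{LPS} and \cite[Chapter~7]{Lu}. So if $m\mid q$ has $i$ prime factors, then $\sup|\mathsf H_m\phi_1|\leq\ell^{O(1)}2^{-i}$.

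Choose $(\lambda_p)_{p\mid q}$ uniformly at random and let $\gamma_a\in\mathcal R(a)$ be the corresponding rotations. Let $a,a'\mid q$ and $m=a/(a,a')$. Given the $\lambda_p$ with $p\mid a'$, Lemma~\ref{lm:rot} shows that $\gamma_a=\gamma'\gamma_{(a,a')}$ with $\gamma'$ uniform in $\mathcal R(m)$. So the expectation of $\phi_1(\gamma_a)\overline{\phi_1(\gamma_{a'})}$ is at most $2\sup|\mathsf H_m\phi_1|$ in absolute value. For random $a,a'$, the primes dividing $q$ divide $m$ independently with probability $1/4$. Therefore
\[
\E_\lambda\big|\E_{a\mid q}\phi_1(\gamma_a)\big|^2\leq\ell^{O(1)}(7/8)^k .
\]
For large $A_0$ we conclude by Chebyshev's inequality, a union bound over $\psi$, and Lemma~\ref{lm:cells}.
\end{proof}

\section{Nilmanifolds}\label{sec:nil}

We first complete the description of $N$. Let $\Lambda=\Lambda_1\oplus\dots\oplus\Lambda_s$ be the free nilpotent Lie ring of step $s$ on $\Lambda_1=\bigoplus_mV_{j_m}$. We multiply the bracket by a fixed integer, so that the Baker--Campbell--Hausdorff product $*$ is given by polynomials with integer coefficients. Then $N=(\Lambda\otimes\R,*)$, and $\Lambda$ is a lattice in $N$. Reduction modulo an integer $R$ is a homomorphism on $\Lambda$ with kernel $R\Lambda$. Let $\Delta_R$ be the automorphism of $N$ which multiplies $\Lambda_i$ by $R^i$. We have
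\[
\Delta_R^{-1}X_\beta=X_{\beta/R},
\]
and for tame $R$ the tuple $\beta/R$ is independent if $\beta$ is.

Rotations act on $V_j\otimes\R$ by $\langle\gamma x,H\rangle=\langle x,H\circ\gamma\rangle$, and hence on $N$. Put $D=s\max j_m$. The lattice $\mathcal H_j$ is a direct summand of the lattice of all integral forms of degree $j$. So the action on $\Lambda\otimes\R$ is given by integer polynomials of degree at most $D$ in the entries of $\gamma$. In particular,
\begin{equation}
m^D\gamma\Lambda\subseteq\Lambda\quad\text{for }\gamma\in\mathcal R(m).\label{eq:denom}
\end{equation}

We extend each $x\in V_j$ to all forms of degree $j$ by means of a fixed integral projection onto $\mathcal H_j$. Let $x[w]$ be its value on the form $v\mapsto(w\cdot v)^j$. Then $x[w]$ is an integral form of degree $j$ in $w$, and we extend the notation linearly in $x$. For isotropic $w\in\C^3$ the forms $(w\cdot v)^j$ are harmonic, and they span $\mathcal H_j\otimes\C$. For such $w$ we have
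\begin{equation}
(\gamma x)[\gamma w]=x[w]\quad\text{and}\quad\nu_j(v)[w]=(w\cdot v)^j.\label{eq:bracket}
\end{equation}

\begin{lemma}\label{lm:phases}
Let $\ell$ be a large split prime and let $j$ range over $1\leq j\leq D$.
\begin{enumerate}
\item Let $x_{j,i}\in\ell^{-D}V_j$. If the phase $\gamma\mapsto\sum_{j,i}\langle\gamma x_{j,i},H_{j,i}\rangle$ is constant, then $x_{j,i}\in V_j$ for all $j,i$.
\item Let $\gamma\in\mathcal R(\ell)$ and $\lambda_\ell(\gamma)=\F_\ell w$. If $x$ and $\gamma x$ lie in $V_j$, then $x[w]=0$ in $\F_\ell$. Moreover $\gamma V_j\not\subseteq V_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Schur orthogonality the matrix coefficients of $V_0,\dots,V_D$ are linearly independent on the dense subgroup $\SO_3(\Q)$ of $\SO_3(\R)$. So their values at suitable fixed rational rotations form an invertible matrix. For large $\ell$ it is invertible over $\Z_\ell$, and (1) follows.

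For (2) write $\ell\gamma\equiv uw^t$. One of the harmonic forms $H=\operatorname{Re}(v_1+iv_2)^j$ and $H=\operatorname{Im}(v_1+iv_2)^j$ has $H(u)\neq0$. Then $H\circ\ell\gamma\equiv H(u)(w\cdot v)^j$ is non-zero modulo $\ell$, and
\[
\ell^j\langle\gamma x,H\rangle=\langle x,H\circ\ell\gamma\rangle\equiv H(u)x[w]\bmod\ell .
\]
This gives both claims.
\end{proof}

The next lemma is a variant of the factorization in \cite{GT}. Coordinates on the Lie algebra $\mathfrak g$ of $G$ refer to a fixed basis which is rational for $\Gamma$ and adapted to the lower central series $G=G_1\supseteq G_2\supseteq\cdots$.

\begin{lemma}\label{lm:normal}
Let $g$ be polynomial of bounded degree. Along a subsequence we have, for $|x|^2=n$,
\[
g(x)=g_{\mathrm{sm}}\Big(\frac x{\sqrt n}\Big)\exp\Big(\sum_m\beta_mQ_m(x)\Big)g_{\mathrm{rat}}(x).
\]
Here $\beta$ is independent, and $Q_m\in\mathfrak g\otimes\mathcal H_{j_m}$ has rational coefficients with tame numerators and denominators. The maps $\log g_{\mathrm{sm}}$ and $\log g_{\mathrm{rat}}$ are polynomials of bounded degree. The first has tame coefficients, and the second has rational coefficients with a tame common denominator.
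\end{lemma}
\begin{proof}
Suppose that such an identity holds up to a factor $\exp(P(x))\in G_i$. For $i=1$ this is trivial. Expand $P$ on the sphere in the $H_{j,i'}$ and go through its real coefficients $\alpha$ one at a time.

If $j=0$, then $\alpha$ is an integer plus a bounded number. If $j\geq1$ and $\beta$ stays independent when we adjoin $\alpha$ in degree $j$, we adjoin it. Otherwise, along a subsequence, $\alpha$ is the sum of three terms: a tame rational combination of the $\beta_m$ of degree $j$, a rational number with tame denominator, and $n^{-j/2}$ times a tame number.

This splits $P$ into three parts of the required shapes. Since $G_i$ is central modulo $G_{i+1}$, we can move them into the three factors at the cost of an error in $G_{i+1}$. The degrees remain bounded, and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}, assuming Theorem~\ref{th:free}]
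If the theorem fails for every $C$, we obtain a sequence of counterexamples with $n\to\infty$. Along no subsequence is there a tame $\eta\neq0$ with $\htt_n(\eta\circ g)$ tame. Also there are functions $F_0$ of mean zero and norm at most $1$ for which $\E_vF_0(g(v)\Gamma)$ is at least $\delta/2$ in absolute value.

Apply Lemma~\ref{lm:normal} and let $s$ be the step of $G$. The $Q_m$ define a linear map $\Lambda_1\otimes\R\to\mathfrak g$. It extends to a homomorphism $\pi\colon N\to G$ with $\pi(X(v))=\exp(\sum\beta_mQ_m(v))$. If $\pi$ were not surjective, the image of $\Lambda_1$ would not span $\mathfrak g/[\mathfrak g,\mathfrak g]$. It would then be annihilated by a tame horizontal character $\eta\neq0$, and $\eta\circ g$ would have tame height. So $\pi$ is surjective.

By the Baker--Campbell--Hausdorff formula there is a tame integer $b$ such that $g_{\mathrm{rat}}(v)\Gamma$ depends only on $v\bmod b$, and such that $\pi(\Delta_b\Lambda)$ fixes all these points of $G/\Gamma$. Hence
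\[
F(u,v,y\Lambda)=F_0\big(g_{\mathrm{sm}}(u)\pi(\Delta_by)g_{\mathrm{rat}}(v)\Gamma\big)
\]
is well defined and has tame norm. As $\pi$ is surjective, its integral over $y$ is $\int F_0=0$. Theorem~\ref{th:free} for $\beta/b$ shows that $\E_vF_0(g(v)\Gamma)$ is negligible, a contradiction.
\end{proof}

Finally we quote the form of the Green--Tao theorem that we need. It is a special case of \cite[Theorem~3]{Len}; compare the factorization theorem in \cite[Section~10]{GT}. A function $F$ on a nilmanifold $G/\Gamma$ of step $s$ has \emph{frequency} $\chi$ if $F(zy)=e(\chi(\log z))F(y)$ for all $z\in G_s$.

\begin{theorem}[Green--Tao, Leng]\label{th:leng}
Fix $G/\Gamma$ of step $s$ and $m\geq1$. There is a constant $C_1$ with the following property. Let $0<\sigma<1/10$ and $K\geq\sigma^{-C_1}$. Let $F$ have frequency $\chi$, with $\Vert F\Vert\leq1$ and $|\chi|\leq1/\sigma$. Let $g_0\in G$, let $\mathcal T\colon\R^m\to\mathfrak g$ be linear, and suppose that
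\[
\big|\E_{x\in\{1,\dots,K\}^m}F(g_0\exp(\mathcal Tx)\Gamma)\big|\geq\sigma .
\]
Then there are horizontal characters $\eta_1,\dots,\eta_t$ of size at most $\sigma^{-C_1}$ such that the coefficients of each linear form $\eta_i(\exp\mathcal Tx)$ are within $\sigma^{-C_1}/K$ of integers, and such that $\chi$ vanishes on all $s$-fold brackets of elements of $\log\bigcap_i\ker\eta_i$.
\end{theorem}

\section{Averaging over split primes}\label{sec:main}

We now prove Theorem~\ref{th:free} by induction on $s$. The first subsection applies to all $s\geq1$ and does not require $\beta$ to be independent.

\subsection{The set-up}\label{sec:setup}

Let $F$ be a function on $S^2\times(\Z/b\Z)^3\times N/\Lambda$ with $\Vert F\Vert\leq1$, and with frequency $\chi\in\Hom(\Lambda_s,\Z)$ in the last variable. Assume that $b$ and $\chi$ are tame. Put $f(v)=F(v/\sqrt n,v,X(v)\Lambda)$ and suppose that
\begin{equation}
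|\E_vf(v)|\geq\epsilon,\quad\text{where $1/\epsilon$ is tame}.\label{eq:bias}
\end{equation}
After decreasing $\epsilon$ we can assume that $1/\epsilon$ exceeds $\log n$, $b$ and $|\chi|$.

We choose the parameters as follows. With $c_0,A_0$ from Lemma~\ref{lm:good}, fix an integer $r$ such that
\begin{equation}
\frac{2rc_0}{s\dim N}\geq D\dim N+3.\label{eq:r}
\end{equation}
Let $A$ be a constant which is large in terms of $N$ and $r$, and put
\[
L=\epsilon^{-A}\quad\text{and}\quad k=\lceil A_0\log 2L\rceil.
\]
Let $\mathcal L$ be the set of split primes in $(L,2L]$. By Lemma~\ref{lm:primes} we can choose a product $q$ of $k$ distinct split primes between $(\log n)^{20}$ and $2(\log n)^{20}$ with $(q,b)=1$. Then
\begin{equation}
L\leq q\leq L^{O(\log\log n)}.\label{eq:q}
\end{equation}
So $q$ is tame, and no $\ell\in\mathcal L$ divides $bq$.

Write $X(v)=Z(v)*Y(v)$, with $Y(v)\in\Lambda$ and $Z(v)$ in a fixed bounded set. We partition $S_n$ into $q^{O(1)}$ \emph{atoms}. On each atom $v\bmod bq$ and $Y(v)\bmod q^D$ are constant, while $v/\sqrt n$ and $Z(v)$ vary by at most $\epsilon^2$. Put
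\[
\Phi(v)=\E_{a\mid q}f(T_av).
\]
We say that $\ell\in\mathcal L$ is \emph{active} for $v$ if $T_\ell v$ is $\ell$-good and $|\Phi(T_\ell v)|\geq\epsilon/2$.

\begin{lemma}\label{lm:E}
There is a subset $E$ of a single atom, with $\mu(E)\geq q^{-O(1)}$, such that each $v\in E$ has at least $\epsilon|\mathcal L|/8$ active primes.
\end{lemma}
\begin{proof}
By Lemma~\ref{lm:T} we have $\E\Phi=\E f$. So $|\Phi|\geq\epsilon/2$ on a set of measure at least $\epsilon/2$. Since $T_\ell$ is a permutation, Lemma~\ref{lm:good} shows that each $\ell$ is active on a set of measure at least $\epsilon/4$. Hence the points with at least $\epsilon|\mathcal L|/8$ active primes have measure at least $\epsilon/8$. We take the atom containing most of them.
\end{proof}

Fix $v_0\in E$. For $v\in E$ we can write
\[
Y(v)=Y(v_0)*q^Dx(v)\quad\text{with }x(v)\in\Lambda.
\]
The rotation $\gamma_{a\ell}(v)=\gamma_a(T_\ell v)\gamma_\ell(v)$ depends on $v\in E$ only through $\lambda=\lambda_\ell(v)$. Given $(\ell,\lambda)$, we write this identity as $\gamma_{a\ell}=\gamma_a'\gamma_\ell$. We call $(\ell,\lambda)$ \emph{good} if the $\gamma_a'$ satisfy \eqref{eq:good}. For $x\in\Lambda$ define
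\[
f_a(x)=F\Big(\frac{\gamma_{a\ell}v_0}{\sqrt n},\gamma_{a\ell}v_0,\gamma_{a\ell}\big(X(v_0)*q^Dx\big)\Lambda\Big)\quad\text{and}\quad\Psi_{\ell,\lambda}(x)=\E_{a\mid q}f_a(x).
\]
By \eqref{eq:denom} these functions depend only on $x\bmod\ell^D$. The equivariance of $X$ and the definition of the atoms give $f(T_{a\ell}v)=f_a(x(v))+O(\epsilon^2)$. So if $\ell$ is active for $v\in E$, then $(\ell,\lambda_\ell(v))$ is good and
\begin{equation}
|\Psi_{\ell,\lambda_\ell(v)}(x(v))|\geq\epsilon/4.\label{eq:large}
\end{equation}

Now fix a good pair $(\ell,\lambda)$. For $\eta\in\Hom(\Lambda_i,\Z)$ and $x\in\Lambda_i$ we have the phase
\[
\psi_{\eta,x}(\gamma)=\eta(\gamma\gamma_\ell q^Dx).
\]
The rational number $\eta(\gamma_{a\ell}q^Dx)$ lies in $\ell^{-D}\Z$ by \eqref{eq:denom}, so it equals $\psi_{\eta,x}(\gamma_a')$ modulo $1$. In particular,
\[
f_a(x+y)=e(\psi_{\chi,y}(\gamma_a'))f_a(x)\quad\text{for }y\in\Lambda_s.
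\]
Let $\mathcal Y$ be the quotient of $\Lambda_s$ by the group of those $y$ for which $\psi_{\chi,y}$ is constant. Then $|\mathcal Y|\leq\ell^{D\dim N}$, and $|\Psi_{\ell,\lambda}(x+y)|$ depends only on the class of $y$ in $\mathcal Y$. For a tuple $\mathbf a=(a_1,\dots,a_{2r})$ of divisors of $q$ put $f_{\mathbf a}=\overline{f_{a_1}}f_{a_2}\cdots\overline{f_{a_{2r-1}}}f_{a_{2r}}$.

\begin{lemma}\label{lm:moment}
There are weights $\omega(\mathbf a)\in\{0,|\mathcal Y|\}$ with $\E_{\mathbf a}\omega(\mathbf a)\leq2$ such that, for all $x\in\Lambda$,
\[
\sum_{y\in\mathcal Y}|\Psi_{\ell,\lambda}(x+y)|^{2r}=\E_{\mathbf a}\,\omega(\mathbf a)f_{\mathbf a}(x).
\]
\end{lemma}
\begin{proof}
Expanding the power gives the identity with
\[
\omega(\mathbf a)=\sum_{y\in\mathcal Y}e\Big(\sum_i(-1)^i\psi_{\chi,y}(\gamma'_{a_i})\Big).
\]
This is the sum of a character of $\mathcal Y$. By \eqref{eq:good} and \eqref{eq:r},
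\[
\E_{\mathbf a}\omega(\mathbf a)=\sum_{y\in\mathcal Y}\big|\E_{a\mid q}e(\psi_{\chi,y}(\gamma_a'))\big|^{2r}\leq1+|\mathcal Y|\ell^{-2rc_0}\leq2.\qedhere
\]
\end{proof}

\subsection{The first step}

The induction starts from the following statement about tori.

\begin{lemma}\label{lm:abelian}
Let $P=\sum_{j\geq1,\,i}\alpha_{j,i}H_{j,i}$ have bounded degree. If $|\E_ve(P(v))|^{-1}$ is tame, then every $\alpha_{j,i}$ is $j$-major.
\end{lemma}

We use Section~\ref{sec:setup} with $s=1$, $b=1$, $\beta=(\alpha_{j,i})$ and $\chi(x)=\sum\langle x_{j,i},H_{j,i}\rangle$, taking for $F$ a constant multiple of $e(\chi)$. Fix one coefficient $\alpha=\alpha_{j,i}$. Until the end of the proof, $Y(v)$ and $Z(v)$ denote the corresponding components, so that
\[
\alpha\nu_j(v)=Y(v)+Z(v)\quad\text{with }Y(v)\in V_j\text{ and }Z(v)\ll1.
\]

For $v\in S_n$ put $v'=v\times(0,0,1)$ and
\[
w(v)=v\times v'+\sqrt{-n}\,v'\in\Z[\sqrt{-n}]^3,\qquad y(v)=Y(v)[w(v)].
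\]
Then $w(v)\neq0$ and $v\times w(v)=\sqrt{-n}\,w(v)$. So $w(v)$ is isotropic and orthogonal to $v$, and the line $\C w(v)$ determines the real vector $v$. We have $w(v)\ll n$, and \eqref{eq:bracket} gives $y(v)=-Z(v)[w(v)]\ll n^j$.

Let $\mathcal X$ be the surface of pairs $(w,y)\in\C^3\times\C$ with $w\neq0$ isotropic, taken modulo $(w,y)\sim(cw,c^jy)$. It is fibred over the conic of isotropic lines. The forms of degree $j$ in $w$, together with $y$, identify it with the cone over a rational normal curve of degree $2j$, with the vertex removed. Degrees of curves refer to this embedding. We obtain distinct points $\mathbf p(v)=(w(v),y(v))\in\mathcal X$.

\begin{lemma}\label{lm:curve}
There are an irreducible curve $\mathcal C\subseteq\mathcal X$ of tame degree, which is not a fibre, and a set $B\subseteq S_n$ with $1/\mu(B)$ tame, such that $\mathbf p(B)\subseteq\mathcal C$.
\end{lemma}
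\begin{proof}
Let $(\ell,\lambda)$ be good and fix a generator $w$ of $\lambda$. By Lemma~\ref{lm:moment} at most $2(4/\epsilon)^{2r}$ classes $x\in\mathcal Y$ satisfy $|\Psi_{\ell,\lambda}(x)|\geq\epsilon/4$. By Lemma~\ref{lm:phases} the class of $x(v)$ in $\mathcal Y$ determines $Y(v)[w]\in\F_\ell$. So, as $v$ runs through the points of $E$ for which $\ell$ is active, \eqref{eq:large} leaves at most
\[
2(\ell+1)(4/\epsilon)^{2r}\leq L^{1.05}
\]
pairs $(w,Y(v)[w])\in\F_\ell^4$.

Put $U=\lceil L^{0.7}\rceil$. Consider integer polynomials $W(w,y)$ of degree at most one in $w_3$ which are homogeneous of degree $jU$ when $y$ has weight $j$. They have at least $U^2$ coefficients. Their values at all the pairs above, for all $\ell\in\mathcal L$, lie in a group of order at most $\exp(3L^{2.05})$. By the pigeonhole principle some $W\neq0$ with coefficients bounded by $e^U$ vanishes at all these pairs.

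Let $v\in E$ and let $\ell$ be active for $v$. Modulo the ideal $(\ell,\sqrt{-n}-\iota_\ell)$ the vector $w(v)$ lies in $\lambda_\ell(v)$. By homogeneity, $\ell$ divides the integer $|W(w(v),y(v))|^2$. This integer is at most $\exp(O(L^{0.7}\log n))$. By Lemma~\ref{lm:primes} the product of the active primes is at least $\exp(\epsilon L/80)$, which is larger. Hence $W$ vanishes on $\mathbf p(E)$.

Since $W$ is not divisible by $w\cdot w$, it cuts out a curve of degree at most $2jU$ on $\mathcal X$. We take the component containing most points of $\mathbf p(E)$. It is not a fibre, because a fibre contains at most one point $\mathbf p(v)$.
\end{proof}

An affine map $h(x)=\gamma x+\varrho$ of $V_j\otimes\R$, with $\gamma\in\SO_3(\R)$, acts on $\mathcal X$ by
\[
h(w,y)=(\gamma w,y+\varrho[\gamma w]).
\]
This action is linear in the projective embedding. Each $c\in V_j\otimes\C$ gives a curve $\mathcal C_c=\{y=c[w]\}$. This curve determines $c$, and $h\mathcal C_c=\mathcal C_{h(c)}$.

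\begin{lemma}\label{lm:section}
We have $\mathcal C=\mathcal C_c$, where the coordinates of $c$ are rational with tame numerators and denominators.
\end{lemma}
\begin{proof}
We first produce symmetries of $\mathcal C$. Let $\xi\in\Z^3$ be any primitive vector. Put $\rho=\mu(B)$ and $M=\rho^{-2}(\log n)^{20}$. For split $p\in(M,2M]$ let $B_p$ be the set of $v\in B$ with $\lambda_p(v)\not\perp\xi$. At most two isotropic lines are orthogonal to $\xi$, so $\mu(T_pB_p)\geq\rho/2$ by Lemma~\ref{lm:cells}. There are more than $4/\rho$ such primes. By Cauchy--Schwarz there are $p\neq p'$ with
\[
\mu(T_pB_p\cap T_{p'}B_{p'})\geq\rho^2/8 .
\]

By \eqref{eq:bracket} we have $\mathbf p(T_pv)=h\,\mathbf p(v)$, where $h$ has linear part $\gamma=\gamma_p(v)$ and translation part
\[
\varrho=Y(T_pv)-\gamma Y(v)=\gamma Z(v)-Z(T_pv).
\]
The vector $\varrho$ is bounded and lies in $p^{-j}V_j$. So the number of possible maps $h$ is tame, and the same holds for the maps $h'$ belonging to $p'$. For one choice of $(h,h')$ the curves $h\mathcal C$ and $h'\mathcal C$ therefore share $n^{1/2-o(1)}$ points. By B\'ezout's inequality they are equal.

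Thus $h'^{-1}h$ preserves $\mathcal C$. Its entries are rational with tame numerators and denominators. Its linear part lies in $\mathcal R(pp')$ and so has infinite order. By Lemma~\ref{lm:rot}, the line of this rotation at $p$ is not orthogonal to $\xi$, so the rotation does not fix $\xi$. Repeating the argument with $\xi$ on its axis, we get two such symmetries with different axes.

Let $x\mapsto\gamma x+\varrho$ be one of them, and now let $\xi$ be its axis. As $\gamma$ has infinite order, its fixed space in $V_j\otimes\C$ is spanned by $\nu_j(\xi)$. Write $\varrho=(1-\gamma)c'+\tau\nu_j(\xi)$. On the part of $\mathcal X$ where $w\cdot\xi\neq0$ we use a coordinate $t\in\C^\times$ on the conic, together with
\[
y'=\frac{y-c'[w]}{(w\cdot\xi)^j}.
\]
The symmetry becomes $(t,y')\mapsto(\zeta t,y'+\tau)$, where $\zeta$ is not a root of unity. The sequences $m\mapsto m^{a}\zeta^{a'm}$ are linearly independent. So for $\tau\neq0$ every orbit would be Zariski dense, which is impossible. Hence $\tau=0$, and $\mathcal C$ meets some curve $y'=\text{const}$ in infinitely many points. This shows that $\mathcal C=\mathcal C_c$ for some $c$.

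The vector $c$ is fixed by both symmetries. By \eqref{eq:bracket} the vectors $\nu_j(\xi)$ for two different axes are not proportional. So these linear equations determine $c$, and Cramer's rule completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:abelian}]
Let $b_0$ be a tame common denominator of $c$, and parametrize the conic by $w_t=(1-t^2,i(1+t^2),2t)$. For $v\in B$ consider the following polynomials in $\Z[i][t]$:
\[
V(t)=v\cdot w_t=(v_1+iv_2)+2v_3t-(v_1-iv_2)t^2,\qquad V_1(t)=b_0(Y(v)-c)[w_t].
\]
The two roots of $V$ correspond to $w(v)$ and its complex conjugate. Since $\mathbf p(v)\in\mathcal C_c$ and $Y(v)-c$ is real, $V_1$ vanishes at both. The content of $V$ divides $2$ because $v$ is primitive. So $V_2=2V_1/V$ lies in $\Z[i][t]$ by Gauss's lemma. By \eqref{eq:bracket},
\[
V\cdot(2b_0\alpha V^{j-1}-V_2)=2b_0(Z(v)+c)[w_t],
\]
and the right side has tame coefficients. In bounded degree, the size of polynomials is multiplicative up to constants. Hence the coefficients of $2b_0\alpha V^{j-1}$ are within $M/\sqrt n$ of $\Z[i]$ for some tame $M$. For $j=1$ this is the claim.

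Let $j\geq2$. Since $v_1^2+v_2^2=n-v_3^2$, the coefficient of $t^{j-1}$ in $2b_0\alpha V^{j-1}$ is a real polynomial in $v_3$ with leading term $2b_0\binom{2j-2}{j-1}\alpha v_3^{j-1}$. We need many values of $v_3$. The divisor function satisfies $\tau(m)^2\ll\sum_{a\mid m,\,a\leq\sqrt m}\tau(a)^{O(1)}$, see \cite{La}, and $z^2\equiv n\bmod a$ has $O(\tau(a))$ solutions. Therefore
\[
\sum_{|z|<\sqrt n}r_2(n-z^2)^2\ll\sqrt n(\log n)^{O(1)} .
\]
By Cauchy--Schwarz and Lemma~\ref{lm:primes}, $v_3$ takes at least $\sqrt n/M'$ values on $B$, with $M'$ tame.

Now we apply \cite[Lemma~4.5]{GT}. It implies that if a real polynomial of degree $m$ lies modulo $1$ in an interval of length $\kappa\leq\rho/2$ at a proportion $\rho<1/2$ of $K$ consecutive integers, then its leading coefficient $\alpha'$ satisfies $\Vert b'\alpha'\Vert\ll\kappa\rho^{-O(1)}K^{-m}$ for some $1\leq b'\ll\rho^{-O(1)}$. We take $m=j-1$, $\kappa=2M/\sqrt n$ and $K\asymp\sqrt n$. This shows that $\alpha$ is $j$-major.
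\end{proof}

\subsection{Estimation of $\Psi_{\ell,\lambda}$ in higher step}

We return to the notation of Section~\ref{sec:setup} and assume that $s\geq2$ and $\chi\neq0$. Let $N'$ and $\Lambda'$ be the quotients of $N$ and $\Lambda$ by their last layers. They are the corresponding objects of step $s-1$.

\begin{lemma}\label{lm:rare}
There is $c_1>0$, independent of $A$, such that the following holds for every good pair $(\ell,\lambda)$. The proportion of classes in $\Lambda'/\ell^D\Lambda'$ which have a lift $x\in\Lambda$ with $|\Psi_{\ell,\lambda}(x)|\geq\epsilon/4$ is at most $\ell^{-c_1/2}$.
\end{lemma}
\begin{proof}
Put $\sigma=\ell^{-c_1}$. Call $\mathbf a$ \emph{exceptional} if $|\E_{x\bmod\ell^D}f_{\mathbf a}(x)|>\sigma$. We will show that the proportion of exceptional tuples is at most $\ell^{-D\dim N-1}$. Lemma~\ref{lm:moment} then gives
\[
\E_{x\bmod\ell^D}\max_{y\in\Lambda_s}|\Psi_{\ell,\lambda}(x+y)|^{2r}\leq2\sigma+\ell^{-1},
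\]
and for large $A$ the lemma follows from Markov's inequality.

Let $\mathbf a$ be exceptional. The function $f_{\mathbf a}(x)$ is obtained by evaluating a function on $(N/\Lambda)^{2r}$ at $g_0*\mathcal Tx$, where
\[
g_0=(\gamma_{a_i\ell}X(v_0))_i\quad\text{and}\quad\mathcal Tx=(\gamma_{a_i\ell}q^Dx)_i .
\]
This function has bounded norm and frequency $((-1)^i\chi)_i$. For large $A$ we have $|\chi|\leq 1/\epsilon\leq\sigma^{-1/2}$. We apply Theorem~\ref{th:leng} with $K$ a very large multiple of $\ell^D$. The linear forms occurring there have coefficients in $\ell^{-D}\Z$, so these coefficients are integers.

We obtain linearly independent horizontal characters $\eta_1,\dots,\eta_t$ of $N^{2r}$ of size $\sigma^{-O(1)}$. Every integer combination $\eta=(\eta^{(1)},\dots,\eta^{(2r)})$ of them satisfies
\begin{equation}
\sum_{i=1}^{2r}\psi_{\eta^{(i)},x}(\gamma'_{a_i})\equiv0\bmod1\quad\text{for all }x\in\Lambda_1.\label{eq:relation}
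\end{equation}
Let $\mathcal B$ be the $s$-linear form on $\Lambda_1\otimes\R$ obtained by applying $\chi$ to the iterated bracket. It is non-zero, since such brackets span $\Lambda_s\otimes\R$. Theorem~\ref{th:leng} also says that $\bigoplus_i(-1)^i\mathcal B$ vanishes on the common kernel $\mathcal W\subseteq(\Lambda_1\otimes\R)^{2r}$ of $\eta_1,\dots,\eta_t$.

We claim that $t\geq2r/s$. The argument is the one used by Tao \cite{Tao2} for the slice rank of a diagonal tensor. Choose $u_1,\dots,u_s$ with $\mathcal B(u_1,\dots,u_s)\neq0$. The spaces
\[
\mathcal W_m=\{z\in\R^{2r}\colon(z_iu_m)_i\in\mathcal W\}
\]
have codimension at most $t$, and
\[
\sum_i(-1)^iz_i^{(1)}\cdots z_i^{(s)}=0\quad\text{whenever }z^{(m)}\in\mathcal W_m .
\]
For $m\geq3$ choose $z^{(m)}\in\mathcal W_m$ with at most $t$ zero coordinates. We are left with a diagonal bilinear form of rank at least $2r-(s-2)t$. It vanishes on $\mathcal W_1\times\mathcal W_2$, so its rank is at most $2t$. This proves the claim.

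Now bring the $\eta_i$ into echelon form with respect to the $2r$ blocks. We find $t'=\lceil2r/(s\dim N)\rceil$ indices $i$ for each of which there is a relation \eqref{eq:relation} of size $\sigma^{-O(1)}$ whose last non-zero block is $\eta^{(i)}$. We choose $c_1$ so small that all entries of these relations are less than $\ell$ in absolute value, and that there are at most $\ell$ possible systems of such relations.

Fix one system and choose $a_1,a_2,\dots$ successively at random. Let $i$ be one of the $t'$ indices. As $\eta^{(i)}\not\equiv0\bmod\ell$, Lemma~\ref{lm:phases} provides $x\in\Lambda_1$, supported in one summand, for which $\psi=\psi_{\eta^{(i)},x}$ is not constant. Then $h\psi$ is not constant for $0<|h|<\ell$. Given the earlier choices, \eqref{eq:relation} prescribes the value $z$ of $\psi(\gamma'_{a_i})$. By \eqref{eq:good} this value is taken with probability at most
\[
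\E_{a\mid q}\Big|\frac1\ell\sum_{h=0}^{\ell-1}e\big(h(\psi(\gamma_a')-z)\big)\Big|^2\leq\ell^{-1}+\ell^{-c_0}.
\]
The proportion of exceptional tuples is therefore at most $\ell(2\ell^{-c_0})^{t'}$. By \eqref{eq:r} this is at most $\ell^{-D\dim N-1}$.
\end{proof}

\subsection{Closing the induction}

Suppose that $\beta$ is independent and that Theorem~\ref{th:free} fails, with $s$ minimal. Along a subsequence the average is at least the reciprocal of a tame quantity. We approximate $F$ by a Fej\'er sum of tame length on the central torus $(\Lambda_s\otimes\R)/\Lambda_s$. The term of frequency $0$ vanishes if $s=1$, and its contribution is negligible by minimality if $s\geq2$. After normalizing, we may thus assume that $F$ has a tame frequency $\chi\neq0$ and that \eqref{eq:bias} holds.

If $s=1$, then $F(u,v,y)=\phi(u,v)e(\chi(y))$. We extend $\phi$ to a Lipschitz function on $(\R/4\Z)^3\times(\Z/b\Z)^3$ and expand it in the same way. This gives $\xi\in\R^3$ with $1$-major entries such that Lemma~\ref{lm:abelian} applies to
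\[
P(v)=\chi(X(v))+\xi\cdot v .
\]
Hence the coefficient of each $H_{j,i}$ in $\chi(X(v))$ is $j$-major. These coefficients are tame integer combinations of the $\beta_m$ with $j_m=j$, and at least one combination is non-trivial. This contradicts the independence of $\beta$.

Now let $s\geq2$, and denote images in $N'$ by a prime. The map $x'\mapsto Y'(v_0)*q^Dx'$ permutes $\Lambda'/\ell^D\Lambda'$. So \eqref{eq:large} and Lemma~\ref{lm:rare} give sets
\[
\mathcal E_\ell\subseteq\mathcal K_\ell\times\Lambda'/\ell^D\Lambda'
\]
of density at most $L^{-c_1/2}$, such that $(\lambda_\ell(v),Y'(v))\in\mathcal E_\ell$ whenever $\ell$ is active for $v\in E$.

Put $J=\lceil(\log\log n)^2\rceil$. For each $v\in E$, a proportion at least $(\epsilon/16)^J$ of the $J$-element subsets of $\mathcal L$ consists of active primes. So there is one such subset $\mathcal J$ for which
\[
\mathcal E=\{v\in S_n\colon(\lambda_\ell(v),Y'(v))\in\mathcal E_\ell\text{ for all }\ell\in\mathcal J\}
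\]
satisfies
\begin{equation}
\mu(\mathcal E)\geq q^{-O(1)}(\epsilon/16)^J.\label{eq:lower}
\end{equation}

We bound $\mu(\mathcal E)$ from above using the theorem in step $s-1$. The number $R=\prod_{\ell\in\mathcal J}\ell^D$ is tame. Fix a compactly supported Lipschitz function $\varphi\geq0$ on $N'$ which is at least $1$ on all $Z'(v)$. Given a coset $Y_1*\Delta_R\Lambda'$ in $\Lambda'$, choose $Y_1$ so that $y_1=\Delta_R^{-1}Y_1$ is bounded, and put
\[
\widetilde\varphi(y\Lambda')=\sum_{z\in\Lambda'}\varphi\big(\Delta_R(y*z*y_1^{-1})\big).
\]
This function has norm $R^{O(1)}$ and integral $\ll[\Lambda':\Delta_R\Lambda']^{-1}$. If $Y'(v)$ lies in the given coset, then $\widetilde\varphi(X'_{\beta/R}(v)\Lambda')\geq1$.

We apply Theorem~\ref{th:free} for $N'$ and $\beta/R$ to the product of $\widetilde\varphi-\int\widetilde\varphi$ and the indicator function of the conditions $\lambda_\ell(v)=\lambda_\ell$, $\ell\in\mathcal J$. Together with Lemma~\ref{lm:cells} this gives
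\[
\mu\{v\colon Y'(v)\in Y_1*\Delta_R\Lambda',\ \lambda_\ell(v)=\lambda_\ell\text{ for }\ell\in\mathcal J\}\ll\frac{1}{[\Lambda':\Delta_R\Lambda']}\prod_{\ell\in\mathcal J}\frac1{\ell+1}.
\]
The bound is uniform, since we may take the worst coset and lines for each $n$. The implied constant does not depend on $J$. Every class modulo $R\Lambda'$ is a union of the same number of cosets of $\Delta_R\Lambda'$. By the Chinese Remainder Theorem we arrive at
\begin{equation}
\mu(\mathcal E)\ll L^{-c_1J/2}.\label{eq:upper}
\end{equation}

For large $A$ we have $16/\epsilon\leq L^{c_1/4}$. Comparing \eqref{eq:lower} with \eqref{eq:upper} and using \eqref{eq:q}, we find
\[
L^{c_1J/4}\ll q^{O(1)}\leq L^{O(\log\log n)}.
\]
This is false for large $n$ by the choice of $J$. Theorem~\ref{th:free} follows, and with it Theorem~\ref{th:main}.

\end{document}
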